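\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\calP}{\mathcal P}

\title{Existence and uniqueness for the network flow\\ from networks of finite length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every planar network of finite length is the initial datum of a flow by curvature of regular networks, that there are only finitely many such flows, and that each is determined by its topology. The arcs need not be differentiable and may meet in cusps. In particular, a network with only triple junctions has exactly one evolution. Lira, Mazzeo, Pluda and S\'aez treated $C^2$ arcs meeting nontangentially and described the flows in terms of expanding solitons. We show that this description is complete for almost every configuration of tangents, but not for all, and that every configuration has finitely many solitons. We also construct a smooth network all of whose flows disconnect. Uniqueness follows from the monotonicity of a spectral invariant from Hamiltonian Floer theory.
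\end{abstract}

\section{Introduction}

A network of curves in the plane is \emph{regular} if its curves are smooth and meet only in threes, at angles of $2\pi/3$. The network flow moves each curve with normal velocity equal to its curvature, preserving these angles and fixing the free ends. It is the gradient flow of length, so the natural class of initial data consists of all networks of finite length. This paper treats that class. A flow of regular networks which exists for $0<t<T$ and tends to a given network $\Gamma_0$ as $t\searrow0$ is called a \emph{flowout} of $\Gamma_0$. Precise definitions, including a mild convention at the fixed ends, are in \S2.

For regular initial networks, existence goes back to Bronsard and Reitich \cite{BR} and Mantegazza, Novaga and Tortorelli \cite{MNT}. G\"o\ss wein, Menzel and Pluda \cite{GMP} proved existence and uniqueness for data of class $W^{2-2/p}_p$, $p>3$, which satisfy the angle condition. For a single Jordan curve of finite length, both are due to Lauer \cite{La}. We refer to \cite{MNPS} for a survey.

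Irregular vertices were treated by Ilmanen, Neves and Schulze \cite{INS}, for arcs of bounded curvature with distinct tangents. They glue in tree-like expanding solitons from \cite{SS,MS}. The closest work to ours is that of Lira, Mazzeo, Pluda and S\'aez \cite{LMPS}. For $C^2$ arcs with distinct tangents they obtain a flowout from every choice of solitons. For $C^\infty$ arcs they prove that it is unique among the flows of the same topology which are smooth on a parabolic blowup. They leave open uniqueness for $C^2$ data, and conjecture that every fan of rays has finitely many solitons. An earlier uniqueness theorem of S\'aez \cite{Sa} concerns tree-like flows with curvature at most $C/\sqrt t$.

Our main result requires no regularity of the arcs, no condition at the interior vertices, and no a priori curvature bound.

\begin{theorem}\label{main}
Let $\Gamma_0$ be an initial network of finite length. Then $\Gamma_0$ has at least one flowout and at most finitely many, and two flowouts with the same topology coincide. If every interior vertex has valence three, there is exactly one flowout.
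\end{theorem}

As in \cite[\S8.2]{LMPS}, a flowout may disconnect the network at a vertex of valence four or more. At a vertex whose arcs have distinct tangents we can say much more about the topologies which occur. A \emph{degenerate soliton} is one in which some edge has length zero.

\begin{theorem}\label{classification}
\begin{itemize}
\item[(a)] Every fan has finitely many solitons.
\item[(b)] For every choice of solitons $S_p$ at nontangential vertices $p$ of $\Gamma_0$, there is a flowout such that $(2t)^{-1/2}(\Gamma(t)-p)\to S_p$ smoothly on compact sets.
\item[(c)] At a nontangential vertex, every flowout has the topology of a soliton or of a degenerate soliton.
\item[(d)] Almost every fan has no degenerate soliton.
\end{itemize}
Hence, if all vertices of valence at least four are nontangential and their fans lie outside a null set, the flowouts correspond bijectively to the choices of solitons at these vertices.
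\end{theorem}

Neither the null set nor the possibility of disconnection can be removed, even for smooth arcs.

\begin{theorem}\label{sharp}
There are networks consisting of four $C^\infty$ arcs with a common endpoint such that
\begin{itemize}
\item[(a)] the vertex is nontangential and its fan has exactly one connected soliton, but there are two connected flowouts; or
\item[(b)] there is no connected flowout.
\end{itemize}
\end{theorem}

For uniqueness, we observe that two flowouts with the same topology differ at each time by a Hamiltonian diffeomorphism. We measure its size by a spectral invariant relative to the network. The Conley--Zehnder index, together with the convexity of all corners of a regular network, shows that this size cannot increase. The use of a Floer-theoretic index to prove uniqueness goes back to Thomas and Yau \cite{TY}, and to \cite{IJS} for Lagrangian expanders. Localizing Floer theory at a compact set is an idea familiar from \cite{EP,Va}.

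For existence, the main difficulty is to prevent nearby sheets of approximating flows from collapsing together. We do this by comparing distance with enclosed area, in the tradition of \cite{Ha,Hu,MNT}. Those estimates preserve a bound which holds initially, and which fails at a cusp. Ours creates the bound after a waiting time proportional to an area. A similar delay appears in \cite{ST}. Near the solitons we follow the strategy of \cite{INS}.

After the preliminaries in \S2, we define the relative spectral invariant in \S3 and prove uniqueness in \S4. Tangent flows are studied in \S5, and the area estimate is proved in \S6. Existence follows in \S7, and \S8 contains the two examples.

\section{Networks and their flowouts}

\subsection{Networks}

\begin{definition}
An \emph{initial network} is a finite connected graph $\Gamma_0$ embedded in $\RR^2$ whose edges have finite length. Its vertices are \emph{exterior}, of valence one, or \emph{interior}, of valence at least three. We require that a punctured neighbourhood in $\Gamma_0$ of each exterior vertex lie strictly on one side of a line through that vertex.
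\end{definition}

The last requirement is automatic if the arc has a tangent there, or if the network lies in a convex domain and meets its boundary exactly at the exterior vertices.

An interior vertex $p$ is \emph{nontangential} if the arclength parametrizations of the arcs leaving it satisfy
\[
\gamma_i(s)=p+s\tau_i+o(s)
\]
with distinct unit vectors $\tau_i$. The union of the rays $\RR^+\tau_i$ is the \emph{fan} at $p$.

Regular networks are embedded, but may be disconnected and may have closed curves as components. On an oriented edge, $\tau$ is the unit tangent, $\nu$ its counterclockwise rotation by $\pi/2$, and $\tau_s=\kappa\nu$. We write $L$ for length.

\subsection{The flow}

A \emph{flow} is a smooth family of regular networks with normal velocity $\kappa\nu$ and fixed exterior vertices. We use the following known results.

\begin{itemize}
\item[(F1)] A regular network has a unique flow, which is continuous in $C^1$ at the initial time. It continues as long as the curvature is bounded and the lengths of the edges are bounded below \cite[Theorems 1.1, 1.2]{GMP}. It is smooth up to the initial time if all compatibility conditions hold. It stays embedded, satisfies $L'=-\int\kappa^2$, and avoids shrinking circles \cite{MNT,MNPS}. In particular $\Gamma(t)$ lies within $\sqrt{2(t-t_0)}$ of $\Gamma(t_0)$.

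\item[(F2)] Let $\rho(x,t)=(4\pi(t_0-t))^{-1/2}e^{-|x-x_0|^2/4(t_0-t)}$. Suppose the flow is proper and of bounded length in a ball, and let $\eta$ be a cutoff supported there and equal to $1$ near $x_0$. Huisken's formula \cite[\S3]{INS} gives
\[
\frac{d}{dt}\int\eta\rho\le-\int\Big(\kappa+\frac{(x-x_0)\cdot\nu}{2(t_0-t)}\Big)^2\eta\rho+Ce^{-c/(t_0-t)} .
\]
The value of $\int\eta\rho$ at time $t_0-r^2$ is the \emph{Gaussian ratio} at scale $r$.

\item[(F3)] Suppose that in a parabolic cylinder all Gaussian ratios at scales $r\le r_0$ are at most $1.51$, which is less than $\sqrt{2\pi/e}$. Then in a smaller cylinder with the same final time, the curvature and its derivatives are bounded, and the lengths of edges are bounded below, in terms of $r_0$ and the two cylinders \cite[Theorem 1.3, Remarks 1.4]{INS}.
\end{itemize}

By Gauss--Bonnet, a face which is a disc with $n$ corners has area satisfying the von Neumann law
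\begin{equation}\label{vN}
A'=(n-6)\pi/3 .
\end{equation}
The three edges at a vertex can be straightened to rays by a diffeomorphism depending smoothly on $t$: extend them, take two as coordinate axes, and reparametrize one axis. Hence every flow is induced by a smooth ambient isotopy.

\begin{lemma}\label{touch}
If an immersed flow is a smooth limit of embedded flows, its double points at any time form a union of components without vertices.
\end{lemma}

\begin{proof}
No vertex is a double point, since the tangent directions of the other sheet would have to fit in a sector of angle $2\pi/3$. At any other double point the two sheets are tangent, and they are ordered at nearby times. They therefore coincide locally, by the strong maximum principle. So the set of double points is open and closed.
\end{proof}

\subsection{Irregular initial data}\label{flowouts}

\begin{definition}
A \emph{flowout} of $\Gamma_0$ is a flow $\Gamma(t)$, $0<t<T$, with the same exterior vertices as $\Gamma_0$, such that $L(\Gamma(t))\to L(\Gamma_0)$ as $t\searrow 0$ and the following holds. There are a finite graph $G$ and a continuous map $f:[0,T)\times G\to\RR^2$ such that $f_t$ parametrizes $\Gamma(t)$ for $t>0$, while $f_0$ maps $G$ onto $\Gamma_0$ and is a homeomorphism over the complement of the interior vertices.
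\end{definition}

We identify flowouts which agree for small $t$. By (F1) they then agree as long as both exist.

Let $p$ be an interior vertex of valence $k$. A small neighbourhood of $G_p=f_0^{-1}(p)$ is a trivalent planar graph with $k$ free ends, or \emph{legs}, labelled by the arcs at $p$. Its isotopy class, as a graph in a disc with labelled legs ending on the boundary, is the \emph{type} of the flowout at $p$. The \emph{topology} of the flowout is the collection of its types.

A bounded face of $G_p$ has area tending to zero with $t$. By \eqref{vN} this area is $(n-6)\pi t/3$, so the face has at least seven corners.

\begin{lemma}\label{euler}
Consider a finite connected trivalent planar graph with $k\ge0$ legs, all in the unbounded face, and $F$ bounded faces, each with at least seven corners. Then $k\ge2$, $F\le\max(k-6,0)$, and there are $k+2F-2$ vertices. Along any simple cycle, the edges leaving outwards outnumber those leaving inwards by at least seven.
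\end{lemma}

\begin{proof}
Euler's formula gives the number of vertices. Let $n_j$ count the corners of the bounded faces and $c$ those of the unbounded face. Counting all corners gives
\[
F\le\sum_j(n_j-6)=3k-6-c .
\]
If $F=0$ the graph is a tree and $k\ge2$. If $F\ge1$, repeatedly delete pairs of legs which share a vertex, making the third edge a leg. This lowers $k$ and preserves $F$. At the end $c\ge2k$, so $F\le k-6$. For the last claim, apply the formula to the part of the graph on and inside the cycle. There $k$ is the number of outward edges and $c-2k$ is the number of inward ones.
\end{proof}

Thus only finitely many types are possible at each vertex. For $k=3$ there is only one.

\medskip
\noindent{\bf Doubling.} It is convenient to eliminate exterior vertices. Take a thin regular neighbourhood of $\Gamma_0$, cut off at each exterior vertex $q$ by a segment of the given line. Glue two copies along these segments by $x\mapsto2q-x$. After rotating the second copy by $\pi$, all gluing maps are translations. We obtain a flat surface $\Sigma$ with trivialized tangent bundle, which deformation retracts to the doubled network.

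By the maximum principle for linear functions, a flowout stays on the same side of the given lines near the exterior vertices for a short time. The odd reflection of a solution is a solution. So the flowout doubles to a flow in $\Sigma$ without exterior vertices, which we still call $\Gamma(t)$. If there are no exterior vertices, $\Sigma$ is just the neighbourhood.

If two flowouts $\Gamma(t)$ and $\Gamma'(t)$ have the same topology, we may take $G=G'$ and $f_0=f_0'$. For small $t$ there is then a smooth compactly supported isotopy of $\Sigma$ taking each edge of $\Gamma(t)$ to the corresponding edge of $\Gamma'(t)$, during which the vertices stay in discs about the vertices of $\Gamma_0$. To see this, cut $\Sigma$ into discs by one arc across each edge of $\Gamma_0$. After removing bigons, each network meets each cut once, and in each disc the two networks have the same type.

\subsection{Expanding solitons}

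A \emph{soliton} for a fan is a finite regular network $S$, possibly disconnected, with $\kappa=x\cdot\nu$ and with exactly one end asymptotic to each ray. Then $\sqrt{2t}\,S$ is a flow. The edges are geodesics of the complete, negatively curved metric $g=e^{|x|^2}|dx|^2$.

Every geodesic ray of $g$ converges exponentially, with derivatives, to a ray from the origin \cite[Lemma 4.3]{INS}. By Clairaut's integral, the direction of that ray depends smoothly on the initial data of the geodesic. Every fan has a connected soliton \cite{MS}, and at most one soliton of each type \cite[Theorem 4.4]{INS}.

By \eqref{vN}, the bounded faces of a soliton have at least seven corners. Lemma \ref{euler} leaves finitely many types, and this proves Theorem \ref{classification}(a).

A \emph{degenerate soliton} is a map from a planar graph whose components are as in Lemma \ref{euler}, taking edges to geodesic segments and legs to geodesic rays asymptotic to the fan, such that some edge has length zero. Such an edge still carries a unit tangent. At each vertex the three tangents must form angles of $2\pi/3$, in the given cyclic order.

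\begin{proof}[Proof of Theorem \ref{classification}(d)]
It suffices to consider one connected graph with $k$ legs and one edge $e$ of length zero. Let $D$ be the set of all such configurations, with arbitrary asymptotic directions. An element is specified by the position and direction of $e$ and the lengths of the other edges. The closing conditions around cycles are analytic, so $D$ is semianalytic.

We claim that the position and direction of $e$, together with the lengths of a suitable set of $k-4$ edges, determine the configuration. We argue by induction on the number of vertices. The claim is clear if the graph is $e$ with four legs. If a vertex off $e$ carries two legs, delete them. This lowers $k$ by one, and one length recovers the deleted vertex.

Otherwise, an end of the tree of $2$-edge-connected components contains a cycle. Along its outer cycle, all outward edges but at most one are legs. By Lemma \ref{euler}, at least seven edges of this cycle have outward edges at both ends. The exceptional outward edge rules out at most two of them, and $e$ is equal or adjacent on the cycle to at most three. Choose another one, $e_1$. Delete it with its endpoints and their legs, so that its two neighbours on the cycle become legs. The new graph is connected and has $k$ legs.

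The three deleted lengths are determined by the new configuration. Indeed, $e_1$ joins two known geodesics at prescribed angles. Two such segments would bound a quadrilateral with angle sum $2\pi$ or a triangle with angle sum $\pi$, or would be two crossings of the same geodesics. None of these is possible in negative curvature. This proves the claim.

Now $D$ is a countable union of manifolds, each of which injects continuously into a manifold of dimension $k-1$. Each therefore has dimension less than $k$, and its image in the space $(S^1)^k$ of fans is null.
\end{proof}

\section{Spectral invariants relative to a network}

\subsection{The spectral invariant}

Cap each boundary circle of $\Sigma$ by a one-holed torus. This gives a closed aspherical surface $M$ into which $\pi_1(\Sigma)$ injects. Extend the area form $\omega$ to $M$, and write $\omega=d\lambda$ on $\Sigma$.

A Hamiltonian $H(u,z)$, $0\le u\le1$, generates the vector field $X_H$ with $\omega(X_H,\cdot)=dH$. Its time-one map is $\phi_H$. With this convention the flow turns counterclockwise about a maximum. We write $H*K$ for the concatenation, first $H$ and then $K$, and put $\bar H(u,z)=-H(1-u,z)$.

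A contractible closed orbit bounding a disc $D$ has action $\int_0^1H\,du+\int_D\omega$. Call it \emph{positive} if, in a trivialization over $D$, the linearized flow rotates every nonzero vector through an angle in $[0,2\pi]$. For an orbit in $\Sigma$ we may use $\lambda$ and the flat trivialization.

We use the following properties of the spectral invariant of the fundamental class, due to Schwarz \cite{Sch}; see also \cite[Chapter 4]{PR}.

\begin{theorem}\label{schwarz}
There are real numbers $c(H)$ such that:
\begin{itemize}
\item[(i)] $c(H)\le c(K)+\int_0^1\max(H-K)\,du$ and $c(H*K)\le c(H)+c(K)$;
\item[(ii)] $c(H)$ depends only on the mean of $H$ and the homotopy class of its path, and is invariant under conjugation, so that $c(H*K)=c(K*H)$;
\item[(iii)] $c(H)=\max H$ if $H$ is autonomous and $C^2$-small;
\item[(iv)] $c(H)$ is the action of a positive orbit.
\end{itemize}
\end{theorem}

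For nondegenerate $H$, the usual form of (iv) says that $c(H)$ is the action of an orbit with the Conley--Zehnder index of a small maximum. In dimension two this index means that all rotation angles lie in $(0,2\pi)$ \cite[Appendix]{HWZ}. The general case follows by approximation. We call a positive orbit of action $c(H)$ a \emph{carrier}. Limits of carriers are carriers.

\begin{lemma}\label{derivative}
For a smooth family of Hamiltonians $H_t$,
\[
c(H_{t_1})-c(H_{t_0})\le\int_{t_0}^{t_1}\max_z\int_0^1\del_tH_t(u,z(u))\,du\,dt ,
\]
where $z$ ranges over the carriers of $H_t$.
\end{lemma}

\begin{proof}
The function $c(H_t)$ is Lipschitz. Near a nondegenerate value of $t$, the orbits form finitely many smooth branches, and the derivative of the action along a branch is the inner integral. This proves the lemma if almost every $H_t$ is nondegenerate. By Sard's theorem and Fubini, that can be arranged by concatenating with an arbitrarily small Hamiltonian independent of $t$. Let the perturbation tend to zero and apply Fatou's lemma.
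\end{proof}

\subsection{The relative invariant}

Let $X\subset\Sigma$ be a connected regular network without exterior vertices which contains a noncontractible loop. For $H$ compactly supported in $\Sigma$, define
\[
c_X(H)=\inf\{c(K*H):K\text{ vanishes near }X\}.
\]
If $Y=\phi_H(X)$, and if $F$ is autonomous with $F<a$ on $X$, then
\begin{equation}\label{triangle}
c_X(H*H')\le c_X(H)+c_Y(H'),\qquad c_X(H*F)\le c_X(H)+a .
\end{equation}
For the first inequality, note that $K*H*K'*H'$ and $K*(K'\circ\phi_H)*H*H'$ have the same invariant. For the second, choose $F_+$ vanishing near $X$ with $F\le a+F_+$. Then $c(K*H*F)\le a+c(F_+*K*H)$, and we take $K=(-F_+)*K'$ with $K'$ any Hamiltonian vanishing near $X$.

A \emph{face walk} follows $X$, turning right at each vertex, so that one face stays on its right. We regard it as a curve of unit tangent vectors, by letting the tangent turn clockwise through $\pi/3$ at each vertex.

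Along the orbit of $H$ starting at $q$, put $S_H(q)=\int_0^1(H+\lambda(\dot z))\,du$. Then $dS_H=\phi_H^*\lambda-\lambda$. Let $\vartheta_H(q,w)$ be the angle through which the linearized flow rotates a vector $w$ at $q$.

A \emph{chord} is a piece $\sigma$ of a face walk, from $(p,v)$ to $(q,w)$, such that $\phi_H(q)=p$ and $\sigma$ followed by the orbit of $q$ is contractible. It may be constant, or go round the walk several times. Its \emph{action} is $\int_\sigma\lambda+S_H(q)$. Let $\zeta(\sigma)\ge0$ be its total clockwise turning at vertices. The chord is \emph{positive} if
\begin{equation}\label{positive}
\int_\sigma\kappa\,ds+\vartheta_H(q,w)\ge\zeta(\sigma).
\end{equation}

\begin{proposition}\label{chords}
\begin{itemize}
\item[(a)] $c_X(H)$ is the action of a positive chord.
\item[(b)] Let $X_t$ be a flow and $H_t$ a smooth family. Let $D_t(q)=\int_0^1\del_tH_t\,du$ along the orbit of $q$. Suppose $b$ is continuous and $D_t(q)-\int_\sigma\kappa\,ds\le b(t)$ for all positive chords at time $t$. Then $c_{X_t}(H_t)-\int^tb$ is nonincreasing.
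\end{itemize}
\end{proposition}

\begin{proof}
Choose a continuous function $\varrho\ge0$ on $M$ which vanishes exactly on $X$ and is smooth elsewhere. We take it smooth up to each edge from either side, with nonzero gradient, and equal to $xy$ in coordinates identifying each corner with a quadrant. Then $|\nabla\varrho|\ge c\sqrt\varrho$ near $X$. The level curves of $\varrho$, with their unit tangents, converge to the face walks.

Let $\chi$ be smooth, with $\chi=0$ on $(-\infty,1]$, $\chi=1$ on $[2,\infty)$, $\chi'>0$ on $(1,2)$, and $\chi\le\chi'$ near $1$. Put
\[
K_n=-n\chi(n\varrho).
\]
Any $K$ vanishing near $X$ satisfies $K\ge K_n$ for large $n$, so $c_X(H)=\lim c(K_n*H)$. The flow of $K_n$ follows the level curves in the direction of the face walks.

We first show that $c(K_n)=0$. A contractible level curve bounds a disc, which cannot contain $X$. It is therefore traversed clockwise and gives no positive orbit. So for $0<a\le1$ the carriers of $aK_n$ are constant, and $c(aK_n)/a\in\{0,-n\}$. This quotient is continuous in $a$ and vanishes for small $a$, which proves the claim. Consequently $c(K_n*H)\ge-c(\bar H)$.

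Now take carriers of $K_n*H$, starting at points $z_n$. Their first parts, along the level curves, have bounded length. On a noncontractible level curve this holds because the whole orbit is contractible and the lift of $\phi_H$ moves points a bounded distance. On a contractible one it holds because each circuit rotates the tangent by $-2\pi$, while $\vartheta_H$ is bounded.

The action is therefore $K_n(z_n)+O(1)$. So $K_n(z_n)$ is bounded, and $\limsup n\varrho(z_n)\le1$. The speed along the level curve is $n^2\chi'|\nabla\varrho|\ge cn^{1/2}|K_n(z_n)|$. Since the length is bounded, $K_n(z_n)\to0$.

A subsequence of the first parts now converges to a chord, and the actions converge to its action. The linearized flow of $K_n$ preserves the tangent of the level curve, and is the identity where $n\varrho\le1$. Positivity of the carriers, applied to this tangent, gives \eqref{positive} in the limit. This proves (a).

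For (b), transport $\varrho$ by an ambient isotopy inducing $X_t$, with velocity $W$. All the bounds above are locally uniform in $t$. Along an orbit of $K_n$ we have $\del_tK_n=-dK_n(W)=\omega(W,\dot z)$. The integral of this over the first part of a carrier is bounded, and along the subsequences above it converges to
\[
\int_\sigma\omega(W,\tau)\,ds=-\int_\sigma\kappa\,ds .
\]
Apply Lemma \ref{derivative} to $K_n*H_t$ and let $n\to\infty$, using Fatou's lemma.
\end{proof}

\section{Uniqueness}

\begin{theorem}\label{unique}
Two flowouts of $\Gamma_0$ with the same topology coincide.
\end{theorem}

Let $X_t$ and $Y_t$ be corresponding components of the two flowouts in $\Sigma$, for $0<t\le t_1$ with $t_1$ small. In this section $G$ denotes their common graph. We use the following remark several times. Since $f_t\to f_0$ uniformly with bounded length, the integral of $\lambda$ along any fixed path in $G$ converges. If the limiting path closes up in the universal cover $\widetilde\Sigma$, the limit is zero, because the lift of $\Gamma_0$ is a tree.

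\begin{lemma}\label{walks}
The network $X_t$ contains a noncontractible loop. Each of its face walks lifts to $\widetilde\Sigma$ as a properly embedded line or as the clockwise boundary of a disc.
\end{lemma}

\begin{proof}
By the remark and \eqref{vN}, the bounded faces of a lift of $X_t$ have at least seven corners. By Lemma \ref{euler} the lift is infinite, and it has no finite part attached by a single edge. A lifted walk which visits a vertex twice, without being periodic in between, runs along both sides of an edge. The portion between the two passages would encircle such a finite part. Finally, a closed lifted walk has the infinite network on its left, so it is clockwise.
\end{proof}

\begin{lemma}\label{moser}
There is a smooth family of Hamiltonians $H_t$, compactly supported in $\Sigma$, such that $\psi_t=\phi_{H_t}$ maps each edge of $X_t$ onto the corresponding edge of $Y_t$. The lift of $\psi_t$ does the same for the lifts of $X_t$ and $Y_t$ near a given lift of $f_0$.
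\end{lemma}

\begin{proof}
Combine the isotopy of \S\ref{flowouts} at time $t_1$ with ambient isotopies inducing the two flows. This gives compactly supported diffeomorphisms $\Phi_{t,u}$, with $\Phi_{t,0}=\mathrm{id}$, such that $\Phi_{t,1}$ has the stated mapping properties.

At a vertex, $d\Phi_{t,1}$ sends three unit vectors with sum zero to positive multiples of three others with sum zero. It is therefore a similarity. So the angle through which the isotopy rotates the tangent of $X_t$ is a continuous function on $X_t$. It follows that $\oint\kappa\,ds$ takes the same value on corresponding cycles of $X_t$ and $Y_t$. Since $\frac d{dt}\oint\lambda=-\oint\kappa\,ds$, and the limits at $t=0$ agree, the integrals $\oint\lambda$ agree too.

Hence $\Phi_{t,1}^*\lambda-\lambda$ has a primitive on $X_t$. Extend it to a smooth compactly supported function $v_t$ on $\Sigma$. Near a vertex this is done by integrating the form radially in a chart where the edges are rays.

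Now apply Moser's argument. Put $\mu=\Phi_{t,u}^*\lambda-\lambda-u\,dv_t$, and define vector fields $V_a$, $0\le a\le1$, by
\[
(\omega+a\,d\mu)(V_a,\cdot)=-\mu .
\]
Let $\Psi_{t,u}$ be their time-one map. Then $\Phi_{t,u}\Psi_{t,u}$ preserves $\lambda$ up to the differential of a compactly supported function, so it is a Hamiltonian isotopy in $u$. For $u=1$ the form $\mu$ vanishes on the tangents of $X_t$. So $V_a$ is tangent to every edge, and $\Psi_{t,1}$ preserves the edges.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unique}]
Define
\[
\Delta(t)=c_{X_t}(H_t)+c_{Y_t}(\bar H_t).
\]

\noindent{\bf Step 1: $\Delta$ is nonincreasing.} At a vertex $d\psi_t$ is a rotation. So for all $(q,w)$ on face walks, $\vartheta_{H_t}(q,w)=\vartheta_t(q)$ for a continuous function $\vartheta_t$ on $X_t$. Along the edges, $d\vartheta_t=\psi_t^*(\kappa\,ds)-\kappa\,ds$.

The standard variation formula for Hamiltonian flows is $dD_t=\omega(\del_t\psi_t,d\psi_t\,\cdot)$. If a point moves on $X_t$ with velocity $V$, its image moves on $Y_t$ with velocity $V'=\del_t\psi_t+d\psi_tV$. Hence, along $X_t$,
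\[
dD_t=\omega(V',d\psi_t\,\cdot)-\omega(V,\cdot)=-\psi_t^*(\kappa\,ds)+\kappa\,ds=-d\vartheta_t .
\]
Thus $D_t+\vartheta_t$ is a constant $b(t)$ on $X_t$. For a positive chord, \eqref{positive} gives
\[
D_t(q)-\int_\sigma\kappa\,ds\le b(t)-\zeta(\sigma)\le b(t).
\]
For $\bar H_t$ the orbits are reversed, so $D_t$ and $\vartheta_t$ change sign and the constant is $-b(t)$. Apply Proposition \ref{chords}(b) twice and add.

\medskip
\noindent{\bf Step 2: $\limsup_{t\to0}\Delta(t)\le0$.} Let $\widehat G$ be the universal cover of $G$. Let $\hat f_t,\hat f_t':\widehat G\to\widetilde\Sigma$ be lifts which converge to the same lift $\hat f_0$. Let $\beta_t,\beta_t'$ be the primitives of $\lambda$ along them which vanish at a base point. Both converge locally uniformly to the same function $\beta_0$.

The lift of $\psi_t$ sends $\hat f_t(x)$ to $\hat f'_t(h_tx)$, where $h_t$ preserves each edge of $\widehat G$. Since $dS_{H_t}=\psi_t^*\lambda-\lambda$, there is a constant $a(t)$ with
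\[
S_{H_t}\circ\hat f_t=\beta_t'\circ h_t-\beta_t+a(t).
\]
Lift a chord to a path from $x$ to $x_1$, and put $x'=h_tx_1$. Then $\hat f_t(x)=\hat f_t'(x')$, and the action is $\beta_t'(x')-\beta_t(x)+a(t)$.

If the face walk bounds a disc, deleting complete circuits increases the action, because they are clockwise. Otherwise $\hat f_0$ is proper on the lifted walk. In either case, for an upper bound we may assume that $x$ and $x'$ lie in a fixed compact set, after a deck transformation. As $t\to0$, any limit pair satisfies $\hat f_0(x)=\hat f_0(x')$, and hence $\beta_0(x)=\beta_0(x')$. Proposition \ref{chords}(a) now gives $c_{X_t}(H_t)\le a(t)+o(1)$. In the same way $c_{Y_t}(\bar H_t)\le-a(t)+o(1)$.

\medskip
\noindent{\bf Step 3: $\Delta(t)\le0$ implies $X_t=Y_t$.} Drop $t$ from the notation. By symmetry, suppose that some point $z\in Y$, not a vertex, lies outside $X$. Choose a function $F$, compactly supported in $\Sigma$, with these properties:
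\begin{itemize}
\item $F$ attains its maximum only at $z$;
\item $F|_Y$ has nonzero derivative along each edge at each vertex;
\item $F|_Y$ is Morse on the edges, and $z$ is its only local maximum.
\end{itemize}
To construct it, let $F$ decrease away from $z$ on a spanning tree rooted at $z$, and give it one interior minimum on each remaining edge. At each vertex use slopes $2,-1,-1$, which extend to a linear function.

Fix $a$ with $\max_XF<a<F(z)$. By \eqref{triangle},
\begin{equation}\label{contra}
c_Y(\eps F)\le c_Y(\bar H)+c_X(H*\eps F)\le\Delta+\eps a\le\eps a .
\end{equation}
Now consider positive chords of $\eps F$ on $Y$ as $\eps\searrow0$. Their endpoints are within $O(\eps)$ of each other in $\widetilde\Sigma$, and $\vartheta_{\eps F}=O(\eps)$. By Lemma \ref{walks}, such a chord has length $O(\eps)$ or makes nearly a whole number of clockwise circuits of a disc. The latter violates \eqref{positive}. So does a short chord which passes through a vertex from one edge to the next.

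Thus both endpoints lie on one closed edge. At a limit point $X_F$ is tangent to that edge, so the limit is a critical point of $F|_Y$. Near it, $\phi_{\eps F}(Y)$ is the normal graph of $-\eps F_s+o(\eps)$. The left side of \eqref{positive} is the angle from $Y$ to this graph, namely $-\eps F_{ss}+o(\eps)$. Hence the critical point is $z$, and the action is $\eps F(z)+o(\eps)$. By Proposition \ref{chords}(a), this contradicts \eqref{contra}.
\end{proof}

\section{Tangent flows}\label{tangent}

Consider a flowout and a nontangential vertex, placed at the origin. Let $U$ be a small neighbourhood of $G_p$, and put $N(t)=(2t)^{-1/2}f_t(U)$. The next two lemmas together prove Theorem \ref{classification}(c).

\begin{lemma}\label{expander}
For every $R$, \ $r^{-2}\int_{r^2/2}^{r^2}\int_{N(t)\cap B_R}(\kappa-x\cdot\nu)^2\,ds\,dt\to0$ as $r\to0$.
\end{lemma}

\begin{proof}
Work on one component of $U$. Following \cite[\S3]{INS}, let $\alpha$ be a primitive of $x\wedge dx+2t\kappa\,ds$, so that $\alpha_s=2t\kappa-x\cdot\nu$. Around a face with $n$ corners and area $A$, its period is $2A+2t(2\pi-n\pi/3)=0$. So $\alpha$ is single valued even when there are loops.

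After adding a function of $t$, $\alpha$ solves the heat equation along the flow, and its derivatives at each vertex sum to zero. Let $\rho$ be the kernel centred at $(0,2r^2)$. The computation of \cite[Lemma 3.3]{INS} gives, for every constant $a$,
\[
\frac d{dt}\int\eta(\alpha-a)^2\rho\le-\int\eta\,\alpha_s^2\rho+Ce^{-c/r^2}\sup(\alpha-a)^2 .
\]
Let $V(t)=\min_a\int\eta(\alpha-a)^2\rho$. The minimizing $a$ lies in the range of $\alpha$. So for almost every $t$, $V'$ satisfies the same inequality with $(\operatorname{osc}\alpha)^2$ in place of the supremum. Moreover $(\operatorname{osc}\alpha)^2\le C+Ct^2\int\kappa^2$, which is integrable in $t$ by (F1).

Choose $t_i\to0$ with $t_i\int\kappa^2\to0$. At these times $\alpha$ converges uniformly, up to constants, to the function $\beta$ on $\Gamma_0$ given on each arc by $\int_0^s\gamma\wedge\gamma'$. Writing $\gamma=s\tau+o(s)$ and integrating by parts shows that $\beta=o(s^2)$. Hence
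\[
\liminf_{t\to0}V(t)\le\int_{\Gamma_0}\eta\beta^2\rho=o(r^4).
\]
It follows that $\int_0^{r^2}\!\int\eta\,\alpha_s^2\rho=o(r^4)$, and rescaling proves the lemma.
\end{proof}

By (F2) and the convergence of lengths, for every $y$ and $r$,
\begin{equation}\label{gauss}
\limsup_{t\to0}\int_{N(t)}\frac{e^{-|x-y|^2/4r^2}}{\sqrt{4\pi r^2}}\le\int_{\text{fan}}\frac{e^{-|x-y|^2/(4r^2+2)}}{\sqrt{\pi(4r^2+2)}} .
\end{equation}
This holds uniformly for bounded $y$ and $r$. The right side is bounded, and there is $R_0$ such that it is at most $5/4$ for $|y|\ge R_0$ and $r\le1$. Enlarge $R_0$ so that, near $p$, the $\sqrt{2t}$-neighbourhoods of distinct arcs are disjoint outside the ball of radius $R_0\sqrt{2t}$.

\begin{lemma}\label{limit}
Suppose $t_j\to0$ and $\int_{N(t_j)\cap B_R}(\kappa-x\cdot\nu)^2\to0$ for every $R$. Then a subsequence of $N(t_j)$ converges in $C^1_{\rm loc}$ to a soliton or degenerate soliton for the fan, with the type of the flowout.
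\end{lemma}

\begin{proof}
Length and $\int\kappa^2$ are locally bounded. So a subsequence converges in $C^1_{\rm loc}$ to a union $N$ of geodesic arcs, counted with multiplicity. By (F1), $N$ lies within distance $1$ of the fan.

Outside $B_{R_0}$ the density of $N$ is less than $3/2$, by \eqref{gauss}. There are therefore no multiple arcs, crossings or limits of vertices in that region. Distance from the origin is convex along geodesics, so each arc there runs out to infinity, where it is asymptotic to a ray of the fan. Two ends asymptotic to the same ray would contradict \eqref{gauss}. Thus $N\setminus B_{R_0}$ has at most one arc near each ray, and it runs from $\del B_{R_0}$ to infinity.

For large $j$, consider the part of $N(t_j)$ outside $B_{2R_0}$ which lies near a given rescaled arc of $\Gamma_0$. It is a nonempty graph with at most two legs. By Lemma \ref{euler} it is a single arc. So all vertices stay in $B_{2R_0}$, each edge converges to a geodesic segment, and each leg converges to a geodesic ray with the correct asymptote. On an edge whose length tends to zero, $\int|\kappa|\to0$, so its tangent converges too.

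If no edge collapses, the limit is embedded. This follows from the proof of Lemma \ref{touch}, with uniqueness of geodesics in place of the maximum principle, since the asymptotic rays are distinct.
\end{proof}

\section{An estimate for area and distance}

Fix $\delta_1>0$ so small that sets of diameter $2\delta_1$ near the network lie in flat charts. We consider flows in which no cycle with at most six vertices has diameter at most $2\delta_1$.

Let $\calP$ be the set of embedded paths in $\Gamma(t)$ with diameter at most $\delta_1$ and at most two vertices in their interior. Call such a path \emph{extreme} if its diameter is $\delta_1$, or if it contains more than two vertices, counting its endpoints. For a path from $p$ to $q$, put
\[
d=q-p,\qquad A=\frac12\int(x-p)\wedge dx,\qquad m(t,\Lambda)=\max_{\calP}\big(A-\Lambda|d|^2\big).
\]
Thus $A$ is the signed area between the path and its secant. Constant paths give $m\ge0$, and $m=0$ means that $|A|\le\Lambda|d|^2$ on $\calP$.

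\begin{proposition}\label{area}
Suppose that for $t_1\le t<t_2$ the length is at most $L$ and all extreme paths have $|d|\ge\delta$. If $\Lambda\ge\max(1,L\delta_1/\delta^2)$, then
\[
m(t,\Lambda)\le\max\big(m(t_1,\Lambda)-\tfrac12(t-t_1),\,0\big).
\]
\end{proposition}

\begin{proof}
Let $Z=A-\Lambda|d|^2$. It suffices to show that $\del_tZ\le-1/2$ at any path $\sigma$ where $Z$ has a positive maximum. Such a path is not extreme, because $|A|\le L\delta_1$. Its endpoints may therefore be varied freely, and
\[
\del_pZ=\tfrac12d\wedge\tau_p+2\Lambda\,d\cdot\tau_p,\qquad\del_qZ=\tfrac12d\wedge\tau_q-2\Lambda\,d\cdot\tau_q .
\]
If an endpoint were a vertex, the derivatives along its three edges would be nonpositive with sum zero. They would all vanish, forcing $d=0$. So neither endpoint is a vertex.

Let $w_p$ and $w_q$ be the total rotations of the vectors $x-p$ and $q-x$ as $x$ runs along $\sigma$. These are determinations of the angles from $\tau_p$ to $d$ and from $d$ to $\tau_q$. The first order conditions say that
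\begin{equation}\label{angles}
w_p\equiv w_q\equiv w:=\arctan4\Lambda\pmod\pi .
\end{equation}
When the endpoints move normally, $\del_tA=-\int_\sigma\kappa\,ds+\frac12d\wedge(\kappa_p\nu_p+\kappa_q\nu_q)$. For $e=\pm1$, direct differentiation then gives
\[
\del_tZ-(\del_p+e\del_q)^2Z=-\int_\sigma\kappa\,ds+e\,\tau_p\wedge\tau_q+4\Lambda(1-e\,\tau_p\cdot\tau_q).
\]
By \eqref{angles} we can choose $e$ so that the last two terms equal $-\sin2w+\tan w\,(1+\cos2w)=0$. At a maximum, therefore,
\begin{equation}\label{dZ}
\del_tZ\le-\int_\sigma\kappa\,ds .
\end{equation}

We claim that $w_p\ge0$. Lift $\sigma$ to polar coordinates $(\theta,r)\in\RR\times[0,\infty)$ about $p$, starting at $(0,0)$. Let $z$ be its first point with $\theta=w_p$ and $r\le|d|$. Follow $\sigma$ to $z$ and then descend radially to $(w_p,0)$. This is a simple arc in the half-plane with endpoints on the boundary. By Green's theorem, $A(p,z)=\frac12\int r^2d\theta$ has the sign of $w_p$.

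Since $z$ lies on the segment $[p,q]$, we have $A(p,q)=A(p,z)+A(z,q)$. If $w_p$ were negative, the subpath from $z$ to $q$ would have larger $A$ and smaller $|d|$, contradicting maximality. This proves the claim, and symmetrically $w_q\ge0$.

By \eqref{angles}, both angles are at least $w$. Hopf's secant argument shows that the total turning of an embedded path, including its corners, is $w_p+w_q$. There are at most two corners, so
\[
\int_\sigma\kappa\,ds\ge2\arctan4-2\pi/3>1/2 .
\]
Together with \eqref{dZ}, this completes the proof.
\end{proof}

\begin{lemma}\label{strip}
Suppose $m(t,\Lambda)=0$. Let two disjoint paths of $\Gamma(t)$ cross a strip of width $2b$ from side to side, and suppose they lie in a subtree all of whose paths belong to $\calP$. Then the region between them has area at least $b^2/4\Lambda$.
\end{lemma}

\begin{proof}
Let the strip be $|x_1|\le b$. Let $\ell(a)$ be the length of the slice of the region at $x_1=a$, and $I(a)$ the area of its part in $|x_1|<a$. For almost every $a$, this part is bounded by subpaths and finitely many vertical segments.

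The form $x\wedge dx$ has a primitive on the subtree. By Stokes' theorem, $I(a)$ is therefore a sum of terms $\pm A$, one for the path joining the ends of each vertical segment. Hence
\[
0<I(a)\le\Lambda\big(\ell(a)+\ell(-a)\big)^2=\Lambda I'(a)^2 .
\]
Integrating $(\sqrt I)'\ge1/(2\sqrt\Lambda)$ from $0$ to $b$ gives the claim.
\end{proof}

\section{Short-time existence}

\begin{theorem}\label{existence}
At each interior vertex $p$ of $\Gamma_0$, choose either
\begin{itemize}
\item[(a)] a soliton $S_p$ for the fan, if $p$ is nontangential; or
\item[(b)] a partition of the arcs into blocks of two or three consecutive arcs, each block to be joined by an arc or a triod.
\end{itemize}
Then there is a flowout with these types. In case (a), $(2t)^{-1/2}(\Gamma(t)-p)\to S_p$ smoothly on compact sets.
\end{theorem}

The choices determine $G$ and $f_0$. We construct the flowout as a limit of classical flows.

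\medskip
\noindent{\bf The approximating flows.} Let $r_n\to0$. Cut each arc where it last leaves the disc of radius $r_n$ about a vertex. Replace the outer parts by disjoint smooth arcs whose lengths and arclength parametrizations differ from the original ones by $o(r_n)$. Near an exterior vertex insert a segment. Near a vertex of kind (b) insert disjoint arcs and regular triods of length $O(r_n)$, straight near their vertices.

Near a vertex of kind (a), insert the fan up to radius $r_n/2$ and join it to the outer arcs by graphs of slope $o(1)$. Round all the corners created where these parts are joined. Then choose $t_n$ so small that $t_n(1+\int|\kappa|)=o(r_n^2)$. Replace the fan by $p+\sqrt{2t_n}\,S_p$ up to radius $r_n/4$, cutting off between $r_n/4$ and $r_n/2$.

The resulting regular networks converge uniformly to $f_0$, and their lengths converge to $L(\Gamma_0)$. Near each vertex they are time slices of smooth flows, so all compatibility conditions hold. Let $\Gamma^n(t)$ be the flow starting from the $n$th network at time $t_n$. At a vertex $p$ of kind (a), define $N^n_p(t)$ as in \S\ref{tangent}.

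The arguments of \S\ref{tangent} apply to $\Gamma^n$ as $n\to\infty$ and $t\to0$ with $t\ge t_n$. Indeed, they use only the following properties, where $p=0$.
\begin{itemize}
\item A face of $G_p$ with $j$ corners has area $(j-6)\pi t/3$.
\item At time $t_n$, on each component, $\alpha$ is constant up to radius $r_n/4$. Beyond that radius it differs from this constant by $O(|x|^2)$, and by $o(|x|^2)$ as $n\to\infty$ and $|x|\to0$. So $V(t_n)=o(r^4)$.
\item The initial length in $B_r$ is $O(r)$. The rescaled initial networks converge, as sets and as measures, to the fan or to a time slice of the soliton flow. In the second case \eqref{gauss} follows by applying (F2) also to that flow.
\end{itemize}

\medskip
\noindent{\bf The continuity argument.} Say that $\Gamma^n(t)$ is \emph{$\eps$-close} if it has a parametrization within $\eps$ of $f_0$, and each $N^n_p(t)$ is within $\eps$ of $S_p$ in $C^1$ on $B_{1/\eps}$. Fix $\delta_1$ small, then $\eps$ small, then $T_0$ small. Let $T_n\le T_0$ be maximal such that the flow exists and is $\eps$-close on $[t_n,T_n)$. On this interval we double it as in \S\ref{flowouts}.

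Cover $G$ by finitely many open sets whose images under $f_0$ have diameter less than $\delta_1/4$. We take each to be an arc, a triod, or a neighbourhood of $G_p$ for a vertex of kind (a). Call their images in $\Gamma^n(t)$ \emph{pieces}. Every point lies in a piece which is a proper flow in a ball of fixed radius about that point.

For every $t_1>0$ there is $\delta>0$, independent of $n$, such that for $t\in[t_n,T_n)$ with $t\ge t_1$:
\begin{itemize}
\item[(P)] extreme paths have $|d|\ge\delta$, and two points of a piece at distance less than $\delta$ are joined in the piece by a path containing at most one vertex.
\end{itemize}
For paths of diameter $\delta_1$ this follows from closeness to $f_0$. The other assertions need proof only at vertices of kind (a). There they follow from closeness to $S_p$ at scale $\sqrt{2t}$, and from the fact that further out each leg stays near its own arc, by (F1). Small cycles lie in some $G_p$ and have at least seven vertices, so \S6 applies.

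\begin{lemma}\label{curvature}
Suppose $m(t,\Lambda)=0$ on $[t_1,t_2)\subset[t_n,T_n)$, and let $t_1'>t_1$. Then on $[t_1',t_2)$ the curvature of $\Gamma^n$ and its derivatives are bounded in terms of $t_1$, $t_1'$ and $\Lambda$, independently of $n$ and $t_2$.
\end{lemma}

\begin{proof}
By (F3) it suffices to bound the Gaussian ratios of the pieces by $1.51$, at times after $(t_1+t_1')/2$ and below a uniform scale. Suppose that this fails along scales $a_j\to0$.

By (F2) the ratios are bounded and almost monotone. So there is a scale between $a_j$ and $\sqrt{a_j}$ at which the rescaled time slice satisfies
\[
\int(\kappa+\tfrac12x\cdot\nu)^2e^{-|x|^2/4}\to0,\qquad\frac1{\sqrt{4\pi}}\int e^{-|x|^2/4}\ge1.51-o(1).
\]
These slices have bounded length ratios, again by (F2). By (P), at most one vertex stays bounded. A subsequence converges in $C^1_{\rm loc}$ to a union of curves with $\kappa=-\frac12x\cdot\nu$. Each has infinite length, but only finite length in any ball.

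On such a curve $\kappa e^{-|x|^2/4}$ is constant and $|\kappa|\le|x|/2$. Since the curve is unbounded, $\kappa=0$. So the limit consists of lines through the origin and at most one regular triod centred there. Embeddedness excludes crossings, so it is a single triod or a line with multiplicity.

If the multiplicity were at least two, two sheets would cross a strip of width $2$ with area tending to zero between them. By (P), Lemma \ref{strip} applies to them, and it is invariant under scaling. This is a contradiction. So the Gaussian length of the limit is at most $3/2$, which is again a contradiction.
\end{proof}

For fixed $n$, we have $m(t_n,\Lambda)=0$ when $\Lambda$ is large. Proposition \ref{area} and Lemma \ref{curvature} then bound the curvature up to time $T_n$. The lengths of the edges are bounded below by $\eps$-closeness. By (F1), $\Gamma^n$ continues smoothly past $T_n$.

\begin{lemma}\label{improve}
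Suppose $s_n\in[t_n,T_n)$ and $s_n\to0$ along a subsequence. Then $N^n_p(s_n)\to S_p$ smoothly on compact sets, and suitable parametrizations of $\Gamma^n(s_n)$ converge uniformly to $f_0$.
\end{lemma}

\begin{proof}
Rescale about $p$ by $(2s_n)^{-1/2}$, so that $s_n$ becomes time $1/2$. If $t_n/s_n$ stays away from zero, extend the flow backwards by the soliton flow in the disc of radius $r_n/4$, whose rescaled radius tends to infinity.

On the time interval $[1/8,1/2]$, the Gaussian ratios at small scales are at most $1.51$. Near the origin this follows from $\eps$-closeness, and elsewhere from \eqref{gauss}. By (F3), a subsequence converges smoothly on compact sets for times in $[1/4,1/2]$. By Lemma \ref{expander}, the limit satisfies $2t\kappa=x\cdot\nu$. So Lemma \ref{limit} applies to $N^n_p(s_n)$. Its limit is nondegenerate by $\eps$-closeness, and has the same fan and type as $S_p$. It therefore equals $S_p$.

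Next, constant speed parametrizations of $\Gamma^n(s_n)$ subconverge to a map $f:G\to\Gamma_0$ of length at most $L(\Gamma_0)$. Up to reparametrization it is within $\eps$ of $f_0$, and it agrees with $f_0$ on the vertices over points of kind (a).

Each edge is at least as long as the reduced path in $\Gamma_0$ homotopic to it with the same endpoints. Suppose a vertex over a point of kind (b) is displaced a distance $\ell$ along $\Gamma_0$. Then at least two of its three reduced paths gain $\ell$, and at most one loses $\ell$. The length bound forces $\ell=0$ at every such vertex, and forces every edge to be traversed monotonically. So $f$ is a reparametrization of $f_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{existence}]
If $T_n\to0$ along a subsequence, Lemma \ref{improve} shows that $\Gamma^n(T_n)$ is $\eps/2$-close for large $n$. This contradicts maximality. So $T_n\ge T>0$ for large $n$.

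Fix $t_0\in(0,T)$ and let $L$ bound all the lengths. By Lemma \ref{improve} there are $t_1<t_0/4$ and $\delta'>0$ with the following property: for large $n$, every path in $\calP$ at time $t_1$ with $|d|<\delta'$ has diameter at most $t_0/(4L)$, and hence $A\le t_0/8$. For a large $\Lambda$ independent of $n$, this gives $m(t_1,\Lambda)\le t_0/8$. By Proposition \ref{area}, $m(t,\Lambda)=0$ for $t\ge t_0/2$. Lemma \ref{curvature} then gives uniform estimates on $[t_0,T)$.

A subsequence therefore converges smoothly on $(0,T)$ to a flow $\Gamma(t)$. No component is doubly covered, since the flow is $\eps$-close to $f_0$. So it is embedded, by Lemma \ref{touch}. By Lemma \ref{improve} and a diagonal argument, it converges to $f_0$ as $t\to0$, and its rescalings converge to the $S_p$. Its length is at most $L(\Gamma_0)$, and so tends to $L(\Gamma_0)$ by lower semicontinuity. With constant speed parametrizations it is a flowout of the prescribed types.
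\end{proof}

This proves Theorem \ref{classification}(b). Choice (b) is available at every vertex, so a flowout always exists. Lemma \ref{euler} and Theorem \ref{unique} give the remaining assertions of Theorems \ref{main} and \ref{classification}.

\section{Final comments and further directions}

\subsection{A flowout which is not modelled on a soliton}

\begin{proof}[Proof of Theorem \ref{sharp}(a)]
Let $\gamma$ be a short circular arc which leaves the origin at angle $\pi/3$ and otherwise lies in the sector $0<\arg<\pi/3$. Let $\Gamma_0$ be the union of $\gamma$ and its reflections in the two axes and in the origin.

The arc $\gamma$, its reflection in the $x$-axis, and the segment $[-1,0]\times\{0\}$ form a regular triod. Its flow is symmetric by uniqueness, so the vertex is a point $(\xi(t),0)$ and the third edge stays on the axis.

On the upper edge, the function $\sqrt3\,x-y$ solves the heat equation. It is nonnegative initially, is positive at the fixed end, and satisfies the Neumann condition at the vertex. By the strong maximum principle and Hopf's lemma it is positive for $t>0$. So $\xi(t)>0$ and the upper edge stays in the sector.

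The part of this flow in $x\ge0$, together with its reflection in the $y$-axis, is thus a connected flowout of $\Gamma_0$. Its new edge is $[-\xi(t),\xi(t)]\times\{0\}$.

Suppose a soliton had this type. By Theorems \ref{unique} and \ref{existence}, the rescalings of our flowout would converge to it. The triod flow is continuous in $C^1$ at $t=0$, so the legs of this soliton would be straight, and hence radial. Both vertices would then lie at the origin, which is impossible.

By Lemma \ref{euler} there are just two connected types with four legs. The other one must be the type of the connected soliton from \cite{MS}, and it gives a second connected flowout.
\end{proof}

The vertex in this example has angles $\pi/3$ and $2\pi/3$, as when two triple junctions collide. The counting statements in \cite[\S8.1]{LMPS} should therefore be read as statements about flows assumed to be modelled on nondegenerate solitons. Theorem \ref{classification} shows that for almost every fan this assumption is automatic.

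\subsection{A network which must disconnect}

\begin{proof}[Proof of Theorem \ref{sharp}(b)]
Let $b_j(x)=\exp(-1/(x-2^{-j}))$ for $x>2^{-j}$, and $b_j=0$ otherwise. For positive numbers $\eps_j$ to be chosen inductively, put
\[
w_1=\sum_{j\text{ odd}}\eps_jb_j,\qquad w_2=\sum_{j\text{ even}}\eps_jb_j\qquad(j\ge1).
\]
Let $\gamma_1,\gamma_2,\gamma_3$ be the graphs of $-w_1$, $0$, $w_2$ over $[0,1]$, and let $\gamma_4=[-1,0]\times\{0\}$. We take the $\eps_j$ so small that the sums converge in $C^\infty$ with slopes at most $1$.

Let $\mu(\Lambda)$ be the supremum of $|A|-\Lambda|d|^2$ over the paths in this star. It is also defined for partial sums, when the arcs overlap, and it depends continuously on $w_1$ and $w_2$.

For any partial sum, $\Lambda\mu(\Lambda)\to0$ as $\Lambda\to\infty$. Indeed, a path which is a graph has $|A|\le C|d|^2$. For a path joining two of the three graphs, let $W\ge0$ be their difference and $x$ the abscissa of one endpoint. Then $|A|\le\int_0^xW+C|d|^2$ and $W(x)\le C|d|$. Since $W$ is nondecreasing, $\int_0^xW=o(W(x))$ as $W(x)\to0$. So $|A|=o(|d|)$, which gives the claim.

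Suppose $\eps_1,\dots,\eps_j$ have been chosen, with $j$ odd. Over $(2^{-j},2^{1-j})$ the partial sums satisfy $w_1>0$ and $w_2=0$. Choose an interval $J$ of length $2b$, and $r>0$, so that the open discs of radius $r$ centred on $J\times\{-r\}$ lie over this interval, between $\gamma_1$ and $\gamma_2$. Then choose $\Lambda\ge j$ and $a$ with
\begin{equation}\label{choice}
\mu(\Lambda)<a<\min(1/j,\,r^2/8),\qquad4bh<b^2/4\Lambda,\quad\text{where }h=a+4a/r .
\end{equation}
Require all later $\eps_i$ to be so small that the full sums still satisfy $\mu(\Lambda)<a$, and $w_2\le a$ on $[0,2^{1-j}]$. For even $j$, do the same with $\gamma_1$ and $\gamma_3$ interchanged.

Suppose there is a connected flowout in which $\gamma_1$ and $\gamma_2$ share a vertex. Take $j$ odd and large. Proposition \ref{area} applies on a fixed interval $(0,t_*)$, since the extreme paths all have diameter $\delta_1$. Near the exterior vertices the doubled arcs are Lipschitz graphs, so $\limsup_{t\to0}m(t,\Lambda)\le\mu(\Lambda)$. Hence $m(2a,\Lambda)=0$.

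By comparison with shrinking circles, the flow avoids $J\times\{-r\}$ up to time $2a$. At that time, its part in $J\times[-r,\infty)$ lies in $J\times[-h,h]$. Consider the path joining the ends of $\gamma_1$ and $\gamma_2$, and the path joining the ends of $\gamma_3$ and $\gamma_4$. They are disjoint. Each has intersection number $\pm1$ with the vertical half-lines rising from $J\times\{-r\}$, as it does at $t=0$. So both cross the rectangle $J\times[-h,h]$.

For large $j$ the crossings lie in a subtree of diameter less than $\delta_1$ with two vertices. Lemma \ref{strip} gives $4bh\ge b^2/4\Lambda$, contradicting \eqref{choice}. Large even $j$ exclude the other connected type in the same way.
\end{proof}

\subsection{Further directions}

We have not determined which degenerate solitons are realized by a given network. Nor have we determined which connected types occur at a tangential vertex of valence four or more. The network of \S8.2 suggests studying connected flows whose topology changes infinitely often as $t\searrow0$; these are not flowouts in our sense.

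It would also be interesting to compare our solutions with the Brakke flows that Kim and Tonegawa \cite{KT} construct from rectifiable data. For triple junctions, Theorem \ref{main} now provides a canonical solution against which to compare them.

\begin{thebibliography}{MNPS}

\bibitem[BR]{BR} L. Bronsard and F. Reitich, On three-phase boundary motion and the singular limit of a vector-valued Ginzburg--Landau equation, \emph{Arch. Rational Mech. Anal.} 124 (1993).

\bibitem[EP]{EP} M. Entov and L. Polterovich, Rigid subsets of symplectic manifolds, \emph{Compos. Math.} 145 (2009).

\bibitem[GMP]{GMP} M. G\"o\ss wein, J. Menzel and A. Pluda, Existence and uniqueness of the motion by curvature of regular networks, \emph{Interfaces Free Bound.} 25 (2023); arXiv:2003.09962.

\bibitem[Ha]{Ha} R. Hamilton, Isoperimetric estimates for the curve shrinking flow in the plane, in \emph{Modern Methods in Complex Analysis}, Ann. of Math. Stud. 137, 1995.

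\bibitem[HWZ]{HWZ} H. Hofer, K. Wysocki and E. Zehnder, Finite energy foliations of tight three-spheres and Hamiltonian dynamics, \emph{Ann. of Math.} 157 (2003).

\bibitem[Hu]{Hu} G. Huisken, A distance comparison principle for evolving curves, \emph{Asian J. Math.} 2 (1998).

\bibitem[INS]{INS} T. Ilmanen, A. Neves and F. Schulze, On short time existence for the planar network flow, \emph{J. Differential Geom.} 111 (2019); arXiv:1407.4756.

\bibitem[IJS]{IJS} Y. Imagi, D. Joyce and J. Oliveira dos Santos, Uniqueness results for special Lagrangians and Lagrangian mean curvature flow expanders in $\mathbb C^m$, \emph{Duke Math. J.} 165 (2016).

\bibitem[KT]{KT} L. Kim and Y. Tonegawa, On the mean curvature flow of grain boundaries, \emph{Ann. Inst. Fourier} 67 (2017).

\bibitem[La]{La} J. Lauer, A new length estimate for curve shortening flow and low regularity initial data, \emph{Geom. Funct. Anal.} 23 (2013); arXiv:1102.5110.

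\bibitem[LMPS]{LMPS} J. Lira, R. Mazzeo, A. Pluda and M. S\'aez, Short-time existence for the network flow, arXiv:2101.04302.

\bibitem[MNPS]{MNPS} C. Mantegazza, M. Novaga, A. Pluda and F. Schulze, Evolution of networks with multiple junctions, arXiv:1611.08254.

\bibitem[MNT]{MNT} C. Mantegazza, M. Novaga and V. M. Tortorelli, Motion by curvature of planar networks, \emph{Ann. Sc. Norm. Super. Pisa} 3 (2004).

\bibitem[MS]{MS} R. Mazzeo and M. S\'aez, Self-similar expanding solutions for the planar network flow, arXiv:0704.3113.

\bibitem[PR]{PR} L. Polterovich and D. Rosen, \emph{Function Theory on Symplectic Manifolds}, CRM Monograph Series 34, AMS, 2014.

\bibitem[Sa]{Sa} M. S\'aez Trumper, Uniqueness of self-similar solutions to the network flow in a given topological class, arXiv:0810.2514.

\bibitem[SS]{SS} O. Schn\"urer and F. Schulze, Self-similarly expanding networks to curve shortening flow, \emph{Ann. Sc. Norm. Super. Pisa} 6 (2007).

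\bibitem[Sch]{Sch} M. Schwarz, On the action spectrum for closed symplectically aspherical manifolds, \emph{Pacific J. Math.} 193 (2000).

\bibitem[ST]{ST} A. Sobnack and P. Topping, Delayed parabolic regularity for curve shortening flow, preprint, 2024.

\bibitem[TY]{TY} R. Thomas and S.-T. Yau, Special Lagrangians, stable bundles and mean curvature flow, \emph{Comm. Anal. Geom.} 10 (2002).

\bibitem[Va]{Va} U. Varolgunes, Mayer--Vietoris property for relative symplectic cohomology, \emph{Geom. Topol.} 25 (2021).

\end{thebibliography}

\end{document}
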